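\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Ine}{Ine}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Characterization of toric volume forms]{Characterization of toric volume forms\\ by their groups of birational transformations}
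\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex variety with a rational volume form has a toric model if and only if its group of volume preserving birational transformations is abstractly isomorphic to that of a torus. No assumption on the dimension is needed. In dimension two we determine all automorphisms of this group. In contrast with the Cremona group, it does not remember the addition of $\C$: its outer automorphism group is $\Z/2\Z\times\Aut(\C^*)$, where $\C^*$ is regarded as an abstract group, and it is not Hopfian. We also show that the $2$-forms with a simple pole along a smooth plane cubic all have isomorphic groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are irreducible and, unless another field is named, defined over $\C$. A \emph{volume form} on a variety $X$ is a non-zero rational differential form $\omega$ of top degree. We denote by $\Bir(X,\omega)$ the group of birational transformations $f$ of $X$ with $f^*\omega=\omega$. The basic example is the torus $T=(\C^*)^n$, $n\geq1$, with
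\[
\omega_n=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},\qquad \cS_n=\Bir(T,\omega_n).
\]
The pair $(X,\omega)$ \emph{has a toric model} if there is a birational map $g\colon X\dto T$ such that $g^*\omega_n\in\C^*\omega$. In the birational geometry of Calabi--Yau pairs this property plays the role of rationality (see \cite{CK,Kal}).

We study two questions. Does the abstract group $\Bir(X,\omega)$ determine $(X,\omega)$? Is every isomorphism between such groups of geometric origin? For diffeomorphisms preserving a volume form or a symplectic form, these questions were treated by Banyaga \cite{Ban}. In algebraic geometry the known results concern varieties without a form. Abstract automorphism groups characterize affine toric surfaces among normal affine surfaces \cite{LRU}, and affine space among connected affine varieties \cite{CRX}. A variety $X$ with $\Bir(X)\simeq\Bir(\PP^n)$ is rational, by Cantat \cite{Can} if $\dim X=n$ and by Regeta, Urech and van Santen \cite{RUvS} in general. To our knowledge, both questions were open for the groups $\cS_n$, already for $n=2$. Our first result is the volume preserving counterpart of the rationality criterion.

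\begin{thm}\label{toric}
Let $X$ be a variety with a volume form $\omega$. Then $\Bir(X,\omega)$ and $\cS_n$ are isomorphic as groups if and only if $\dim X=n$ and $(X,\omega)$ has a toric model.

More precisely, for every isomorphism $\varphi\colon\cS_n\to\Bir(X,\omega)$ there is a birational map $g\colon X\dto T$ such that $g^*\omega_n\in\C^*\omega$ and $g\varphi(T)g^{-1}=T$.
\end{thm}

We next consider the group $\cS_2$ of symplectic birational transformations of the plane, which was studied by Usnich \cite{Usn} and Blanc \cite{Bla}. D\'eserti proved that every automorphism of $\Bir(\PP^2)$ is inner up to a field automorphism of $\C$ \cite{Des1}. The analogous statement for $\cS_2$ is false. Let $\cS_2^\pm$ be the group of birational maps $f$ with $f^*\omega_2=\pm\omega_2$, and let $\Aut(\C^*)$ be the group of all automorphisms of the abstract group $\C^*$.

\begin{thm}\label{aut}
There is an action $\alpha\mapsto\theta_\alpha$ of $\Aut(\C^*)$ on $\cS_2$ by degree preserving group automorphisms, such that $\theta_\alpha$ restricts to $\alpha\times\alpha$ on $T$. Every automorphism of $\cS_2$ is of the form $f\mapsto g\,\theta_\alpha(f)\,g^{-1}$ for a unique $g\in\cS_2^\pm$ and a unique $\alpha\in\Aut(\C^*)$. In particular,
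\[
\Out(\cS_2)\simeq\Z/2\Z\times\Aut(\C^*).
\]
\end{thm}

D\'eserti's theorem that $\Bir(\PP^2)$ is Hopfian \cite{Des2} fails for $\cS_2$ as well (Example~\ref{hopf}). Moreover, the analogues of $\cS_2$ over non-isomorphic algebraically closed fields can be isomorphic (Example~\ref{fields}). We do not determine the automorphisms of $\cS_n$ for $n\geq3$.

The form $\omega_2$ has simple poles along a triangle in $\PP^2$. Theorem~\ref{toric} has no analogue when the triangle is replaced by a smooth cubic $C$. Let $\omega_C$ be a $2$-form on $\PP^2$ with divisor $-C$. Recall that the \emph{decomposition group} $\Dec(C)$ consists of the elements of $\Bir(\PP^2)$ that map $C$ birationally to itself. The \emph{inertia group} $\Ine(C)$ is the kernel of the restriction $\Dec(C)\to\Aut(C)$.

\begin{thm}\label{cubic}
Let $C$ and $C'$ be any two smooth plane cubics. There is a degree preserving isomorphism $\Bir(\PP^2,\omega_C)\to\Bir(\PP^2,\omega_{C'})$ that maps $\Ine(C)$ onto $\Ine(C')$. If neither curve has $j$-invariant $0$ or $1728$, then it extends to an isomorphism $\Dec(C)\to\Dec(C')$.
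\end{thm}

On every blow-up of $\PP^2$, the curve $C$ is the only non-rational pole of $\omega_C$. So cubics with distinct rational $j$-invariants give pairs that are not birational, even after a field automorphism.

The proof of Theorem~\ref{toric} uses two known ideas. From \cite{CRX,RUvS} we take the study of a self-centralizing commutative subgroup through the algebraic families it contains. From Liendo, Regeta and Urech \cite{LRU} we take the use of divisibility to detect algebraicity, which they established for surfaces. We show that, up to countable index, $\varphi(T)$ is the group of points of an algebraic group over a function field $K$. Divisibility and the action of $\SL_n(\Z)$ on torsion then force $K=\C$.

The isomorphisms in Theorems~\ref{aut} and~\ref{cubic} are obtained by relabelling points in a Picard lattice of infinite rank. The underlying principle is that a blow-up of the plane along a cubic is governed by its Picard lattice and by the group law of the cubic. It goes back to the Torelli theorems of Looijenga \cite{Loo}, McMullen \cite{McM}, and Gross, Hacking and Keel \cite{GHK1}. We do not need these theorems, since we compute directly with generators.

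\section{Birational transformations and volume forms}

This section collects the elementary facts that we need.

\subsection{Families}

Following Demazure \cite{Dem}, a \emph{family} $(f_v)_{v\in V}$ in $\Bir(X)$, parametrized by a variety $V$, is given by a birational self-map of $V\times X$ over $V$ which is an isomorphism between two open sets that surject onto $V$. Inverses of families are families. The product of families parametrized by $V$ and $V'$ is a family parametrized by $V\times V'$.

\begin{lem}\label{families}
\begin{enumerate}[\rm(a)]
\item The group $\Bir(X)$ is covered by countably many families.
\item Let $(f_v)$ be a family, let $g\in\Bir(X)$, and let $\eta,\eta'$ be rational functions or rational forms on $X$. Each of the conditions $f_v=g$, $f_vg=gf_v$ and $f_v^*\eta=\eta'$ defines a closed subset of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may take $X$ projective. The graphs of birational maps form a constructible subset of each of the countably many components of the Hilbert scheme of $X\times X$. Over a dense open part of any irreducible locally closed piece of this subset, the universal graph defines a family. We conclude by Noetherian induction.

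(b) In each case the complement is the projection of an open subset of $V\times X$, namely the set where both sides are defined and differ.
\end{proof}

\subsection{Translations}

\begin{lem}\label{transl}
Let $f\colon H\dto H'$ be a birational map between connected commutative algebraic groups over an algebraically closed field of characteristic zero. Assume that $f$ conjugates the translations by the elements of a Zariski dense set $\Gamma\subset H$ to translations. Then $f$ is an isomorphism of algebraic groups followed by a translation. If $H=H'$ and $f$ commutes with $\Gamma$, then $f$ is a translation.
\end{lem}

\begin{proof}
The rational map $(\gamma,x)\mapsto f(x+\gamma)-f(x)$ is defined at some point of every $\{\gamma\}\times H$. It is independent of $x$ for $\gamma\in\Gamma$, hence for all $\gamma$. So $f(x+\gamma)=f(x)+u(\gamma)$ for a morphism $u\colon H\to H'$. It follows that $u$ is a homomorphism and that $f-u$ is constant. Being birational, $u$ is an isomorphism. If $f$ commutes with $\Gamma$, then $u=\id$.
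\end{proof}

We regard $\GL_n(\Z)$ as the group of monomial transformations of $T$. A matrix multiplies $\omega_n$ by its determinant. Since a proper closed subgroup of $T$ has uncountable index, we obtain the following.

\begin{cor}\label{centralizer}
The centralizer in $\cS_n$ of any subgroup of countable index of $T$ is $T$. The normalizer of $T$ in $\Bir(T)$ is $T\rtimes\GL_n(\Z)$, and its normalizer in $\cS_n$ is $T\rtimes\SL_n(\Z)$.
\end{cor}

\subsection{The lattice of a cubic}\label{lattice}

Let $\omega$ be a $2$-form on $\PP^2$ with divisor $-D$, where $D$ is a triangle or a smooth cubic. A \emph{model} of $\omega$ is a smooth projective surface $Y$, with a birational map to $\PP^2$, on which $\omega$ has no zeros. If we blow up a point of a model at which the polar divisor has multiplicity $k$, then $\omega$ has order $1-k$ along the exceptional curve. So the blow-up is again a model exactly when the point lies on the polar divisor.

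\begin{lem}\label{directed}
Any two models are dominated by a third one.
\end{lem}

\begin{proof}
Let $Y$ and $Y'$ be models, and resolve $Y\dto Y'$ by blowing up its base-points. Suppose that one of them is not on the polar divisor. Then $\omega$ vanishes along every exceptional curve above this point. The last of these curves is not contracted by the morphism to $Y'$. So $\omega$ has a zero on $Y'$, a contradiction. Hence the resolution is a model.
\end{proof}

We can therefore form the direct limit under pull-back
\[
\Lambda_\omega=\varinjlim_Y\Pic(Y)
\]
over all models. It carries the intersection form and contains the class $\ell$ of a line. A transformation $f$ with $f^*\omega\in\C^*\omega$ permutes the models. So it acts on $\Lambda_\omega$ by an isometry $f_*$, and $\deg f=\ell\cdot f_*\ell$.

\begin{lem}\label{faithful}
This action is faithful.
\end{lem}

\begin{proof}
If $f_*\ell=\ell$, then $f$ is linear. If $f_*$ also fixes the exceptional class of every smooth point of $D$, then $f$ fixes $D$ pointwise, and so $f=\id$.
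\end{proof}

\section{Commutative groups of volume preserving transformations}

In this section $X$ is a variety of any dimension with a volume form $\omega$.

\subsection{Self-centralizing subgroups}

\begin{prop}\label{structure}
Let $B\subset\Bir(X,\omega)$ be a subgroup that equals its own centralizer in $\Bir(X,\omega)$. Then $B$ has a subgroup $B^\circ$ of countable index with the following properties, where $K=\C(X)^{B^\circ}$.
\begin{enumerate}[\rm(a)]
\item The field $\C(X)$ is the function field of a torsor under a connected commutative algebraic $K$-group $H$.
\item The group $H(K)$ consists of the elements of $\Bir(X)$ that act trivially on $K$ and commute with $B^\circ$. We have $B^\circ\subset H(K)\subset\Bir(X,\omega)$.
\item Every $g\in\Bir(X)$ that normalizes $B$ preserves $K$. Conjugation by $g$ on $H(K)$ comes from an automorphism of $H$ which is semilinear with respect to the action of $g$ on $K$.
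\end{enumerate}
\end{prop}

\begin{proof}
The group $B$ is commutative. By Lemma~\ref{families}, it is the union of countably many families. Let $B^\circ$ be the union of all the families in $B$ that contain the identity. This is a subgroup, and it is normalized by the normalizer of $B$. Every family in $B$ lies in one coset of $B^\circ$, so the index is countable.

If $h\in\C(X)$ is algebraic over $K$, then its $B^\circ$-orbit is finite. By Lemma~\ref{families}(b), every family in $B^\circ$ through the identity then fixes $h$. So $K$ is algebraically closed in $\C(X)$. Let $\pi\colon X\dto Z$ be a dominant rational map with $\C(Z)=K$. Its geometric generic fiber $F$ is a variety over $\overline K$.

\smallskip
\emph{The orbits are dense in the fibers.} We use Rosenlicht's argument. Take $X$ projective, and let $R\subset X\times X$ be the closure of the union of the graphs of the elements of $B^\circ$. The corresponding closure for a single family is irreducible, and two families through the identity are both contained in their product. Hence $R$ is the closure of the graphs of one family $(f_v)_{v\in V}$ in $B^\circ$.

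The variety $R$ is stable under $b\times\id$ for $b\in B^\circ$. So the rational map that sends $x$ to the Hilbert point of the fiber $R_x\subset X$ is $B^\circ$-invariant, and factors through $\pi$. Since $x\in R_x$, the fiber of $\pi$ through a general point $x$ is contained in $R_x$. Therefore the rational map
\[
V_{\overline K}\times F\dto F\times F,\qquad (v,z)\mapsto(z,f_v(z)),
\]
is dominant.

\smallskip
\emph{The group law.} For a general point $z_0\in F$, the map $o\colon V_{\overline K}\dto F$, $v\mapsto f_v(z_0)$, is dominant. Commutativity gives $f_v(o(w))=f_w(o(v))$. So for general $v$ the map $f_v$ depends only on $o(v)$. As the characteristic is zero, there is a rational map $m\colon F\times F\dto F$ with $m(o(v),z)=f_v(z)$.

The law $m$ is commutative. It is associative, because both ways of multiplying $o(u)$, $o(v)$, $o(w)$ give $f_uf_vf_w(z_0)$. Moreover, $(z,z')\mapsto(z,m(z,z'))$ is birational. By Weil's theorem \cite{Wei}, a variety with such a law is birational to an algebraic group $H$, compatibly with the laws. The general members of our family form a dense set of translations of $H$. By Lemma~\ref{transl}, the group $B^\circ$ acts on $H$ by translations. It is Zariski dense in $H$, since $V(\C)$ is dense in $V_{\overline K}$.

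\smallskip
\emph{Descent.} The group $H$ and the map $F\dto H$ are defined over a finite Galois extension of $K$. Each Galois conjugate of $H$ is related to $H$ by a $B^\circ$-equivariant birational map. By Lemma~\ref{transl}, this map is an isomorphism of groups followed by a translation. We obtain descent data for the variety $H$ and, dropping the translations, for the group $H$. They are effective because $H$ is quasi-projective. This proves (a), where $H$ now denotes the $K$-form of the group.

Lemma~\ref{transl} also gives the description of $H(K)$ in (b), and with it the inclusion $B^\circ\subset H(K)$. An element $g$ as in (c) normalizes $B^\circ$, so it preserves $K$, and (c) follows from the same lemma.

Finally, let $\omega_H$ be a non-zero invariant form of top degree on the torsor, and let $\eta$ be a volume form on $Z$. The volume form $\omega_H\wedge\pi^*\eta$ on $X$ is invariant under $H(K)$. Its ratio with $\omega$ is invariant under $B^\circ$, hence lies in $K$. So $H(K)$ preserves $\omega$.
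\end{proof}

\subsection{Divisibility over function fields}

\begin{lem}\label{divisible}
Let $K\neq\C$ be a finitely generated extension of $\C$, and let $H$ be a commutative algebraic $K$-group that contains a non-trivial torus $Q$. Then $H(K)/2H(K)$ is uncountable.
\end{lem}

\begin{proof}
The group $H(K)/Q(K)$ has finite $2$-torsion, so the map $Q(K)/2Q(K)\to H(K)/2H(K)$ has finite kernel. We may thus assume that $H=Q$.

Let $K'/K$ be a finite Galois extension that splits $Q$, and write $Q(K')=(K'^*)^r$. Let $\lambda$ be the inclusion of the first factor. Choose a non-constant $h\in K'$ whose Galois conjugates are pairwise distinct. For $c\in\C$ we set
\[
q_c=\prod_{\sigma\in\operatorname{Gal}(K'/K)}(\sigma\lambda)(\sigma h-c)\ \in Q(K).
\]
Fix a normal projective variety with function field $K'$, and on it a prime divisor $D_c$ along which $h-c$ vanishes. The $D_c$ are pairwise distinct. For all but finitely many $c$, the function $h-c$ has order one along $D_c$ and the functions $\sigma h-h$, $\sigma\neq1$, have order zero. Then $\sigma h-c$ has order zero for $\sigma\neq1$, and the first coordinate of $q_c$ has order one along $D_c$.

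The divisor of the first coordinate, taken modulo $2$, depends only on the class in $Q(K)/2Q(K)$, and it has finite support. Hence each class contains $q_c$ for only finitely many $c$.
\end{proof}

\section{Isomorphisms between groups of area preserving transformations}

\subsection{The triangle}\label{triangle}

In this subsection $T=(\C^*)^2$, with coordinates $x,y$. We write a transformation as the image of $(x,y)$, and we set
\[
\mu=\big(x,(1+x)y\big),\qquad P=\mu\circ(y,x^{-1})=\Big(y,\frac{1+y}{x}\Big).
\]
The map $P$ has order five.

\begin{thm}[Blanc \cite{Bla}]\label{blanc}
The group $\cS_2$ is generated by $T$, $\SL_2(\Z)$ and $P$. Equivalently, it is generated by $T$, $\SL_2(\Z)$ and $\mu$.
\end{thm}

For a primitive vector $v=(v_1,v_2)\in\Z^2$, let $D_v$ be the toric divisor along which $x$ and $y$ have orders $v_1$ and $v_2$. The monomial $z_v=x^{v_2}y^{-v_1}$ identifies the open orbit of $D_v$ with $\C^*$. We write $(v,a)$ for the point of $D_v$ where $z_v=a$.

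The polar divisor of $\omega_2$ on a toric surface is the toric boundary. Blowing up a smooth point of it creates no new pole, and commutes with blowing up nodes. So every model that dominates $\PP^2$ is of the following form $Y(\Sigma,m)$. Take the smooth projective toric surface of a fan $\Sigma$, and a finitely supported function $m\geq0$ on the points $(v,a)$ of its boundary. Then blow up each point $(v,a)$ exactly $m(v,a)$ times, always on the strict transform of $D_v$. It follows that
\[
\Lambda_{\omega_2}=\Lambda_{\mathrm{tor}}\oplus\bigoplus_{v,\ a\in\C^*,\ i\geq1}\Z\,e_{v,a,i}.
\]
Here $\Lambda_{\mathrm{tor}}$ is the limit of the Picard groups of the toric surfaces, and $e_{v,a,i}$ is the total transform of the exceptional curve of the $i$-th blow-up at $(v,a)$. The sum is orthogonal, and $\ell\in\Lambda_{\mathrm{tor}}$.

\begin{lem}\label{sign}
If $g\in\Bir(\PP^2)$ and $g^*\omega_2=c\,\omega_2$ with $c\in\C^*$, then $c=\pm1$.
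\end{lem}

\begin{proof}
By Lemma~\ref{directed}, $g$ lifts to an isomorphism $Y(\Sigma,m)\to Y(\Sigma',m')$. On both surfaces, the residue of $\omega_2$ along a polar curve $D_v$ is $\pm dz_v/z_v$. The residues of this $1$-form are $\pm1$.
\end{proof}

\begin{prop}\label{theta}
For every $\alpha\in\Aut(\C^*)$ there is a unique automorphism $\theta_\alpha$ of $\cS_2$ that restricts to $\alpha\times\alpha$ on $T$ and fixes $\mu$ and every element of $\SL_2(\Z)$. It preserves degrees, and $\theta_{\alpha\beta}=\theta_\alpha\theta_\beta$.
\end{prop}

\begin{proof}
Let $\hat\alpha$ be the isometry of $\Lambda_{\omega_2}$ that is the identity on $\Lambda_{\mathrm{tor}}$ and sends $e_{v,a,i}$ to $e_{v,\alpha(a),i}$. We conjugate the generators of $\cS_2$ by $\hat\alpha$.

An element $t\in T$ acts trivially on $\Lambda_{\mathrm{tor}}$ and sends $e_{v,a,i}$ to $e_{v,z_v(t)a,i}$. Since $z_v$ is a monomial, $\hat\alpha t_*\hat\alpha^{-1}$ is the action of $(\alpha\times\alpha)(t)$.

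An element $g\in\SL_2(\Z)$ satisfies $z_{gv}\circ g=z_v$. So it preserves $\Lambda_{\mathrm{tor}}$ and sends $e_{v,a,i}$ to $e_{gv,a,i}$. Hence $g_*$ commutes with $\hat\alpha$.

To treat $\mu$, we view it as an elementary transformation, as in \cite{GHK2}. Set $v_\pm=(0,\pm1)$ and $\bar\mu(v)=(v_1,v_2+\min(0,v_1))$. Let $\Sigma$ be a smooth complete fan containing the rays $v_\pm$. Then $\Sigma'=\bar\mu(\Sigma)$ is again such a fan, and $x$ defines a morphism from both toric surfaces to $\PP^1$. Let $Y_\Sigma$ be the blow-up of the first surface at $(v_-,-1)$, and let $Y'_\Sigma$ be the blow-up of the second at $(v_+,-1)$.

Over $\PP^1\setminus\{-1,\infty\}$, the map $\mu$ is the action of the regular $T$-valued function $(1,1+x)$. Near $x=\infty$, it is the action of $(1,1+x^{-1})$ followed by the monomial map $(x,xy)$. Near $x=-1$, it blows up $(v_-,-1)$ and contracts the fiber to $(v_+,-1)$. Therefore $\mu$ induces an isomorphism $Y_\Sigma\to Y'_\Sigma$. As $1+x$ equals $1$ at $x=0$ and $1+x^{-1}$ equals $1$ at $x=\infty$, this isomorphism sends each boundary point $(v,a)$ to $(\bar\mu(v),a)$. Hence $\mu_*$ maps $\Pic(Y_\Sigma)$ onto $\Pic(Y'_\Sigma)$, and for $i\geq1$ we have
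\begin{align*}
\mu_*e_{v,a,i}&=e_{\bar\mu(v),a,i}\qquad\text{if }(v,a)\neq(v_\pm,-1),\\
\mu_*e_{v_-,-1,i+1}&=e_{v_-,-1,i},\\
\mu_*e_{v_+,-1,i}&=e_{v_+,-1,i+1}.
\end{align*}
Now $\alpha(-1)=-1$, because $-1$ is the only element of order two in $\C^*$. So $\hat\alpha$ is the identity on $\Pic(Y_\Sigma)$ and on $\Pic(Y'_\Sigma)$, and it is compatible with the three formulas. The groups $\Pic(Y_\Sigma)$ and the classes on the left of these formulas generate $\Lambda_{\omega_2}$. Thus $\mu_*$ commutes with $\hat\alpha$.

By Theorem~\ref{blanc} and Lemma~\ref{faithful}, conjugation by $\hat\alpha$ defines an automorphism $\theta_\alpha$ of $\cS_2$ with the required values on the generators. It preserves degrees, since $\hat\alpha$ is an isometry fixing $\ell$. The remaining claims can be checked on the generators.
\end{proof}

\subsection{Smooth cubics}

Let $C\subset\PP^2$ be a smooth cubic. We give it the group law whose origin $o$ is a flex.

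Let $f\in\Dec(C)$, and let $\widetilde C$ be the strict transform of $C$ on a resolution $Y$ of $f$. Since $C$ is smooth, both $\omega_C$ and $f^*\omega_C$ lie in the one-dimensional space $H^0(Y,K_Y+\widetilde C)$. So $f^*\omega_C=c\,\omega_C$ for some $c\in\C^*$. Taking residues, we see that $c=1$ if and only if $f|_C$ is a translation. Conversely, a map that preserves $\omega_C$ preserves its only non-rational pole. Hence $\Dec(C)$ acts faithfully on $\Lambda_{\omega_C}$, and
\begin{equation}\label{translations}
\Bir(\PP^2,\omega_C)=\{f\in\Dec(C)\mid f|_C\text{ is a translation}\}.
\end{equation}

The models that dominate $\PP^2$ are the surfaces $Y(\Delta)$, where $\Delta$ is an effective divisor on $C$ and each $p\in C$ is blown up $\Delta(p)$ times along the strict transform of $C$. With notation as before,
\[
\Lambda_{\omega_C}=\Z\ell\oplus\bigoplus_{p\in C,\ i\geq1}\Z\,e_{p,i}.
\]

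We recall the linear and quadratic elements of $\Dec(C)$ (compare \cite{Dil}). An automorphism $\gamma$ of the curve $C$ extends to a linear map $l_\gamma$ if and only if $3\gamma^{-1}(o)=o$. In this case
\begin{equation}\label{linear}
(l_\gamma)_*\ell=\ell,\qquad (l_\gamma)_*e_{p,i}=e_{\gamma(p),i}.
\end{equation}

Now let $\Delta$ be the effective divisor formed by three points $p_1,p_2,p_3$ of $C$, not necessarily distinct, whose sum $s$ in the group $C$ is different from $o$. The scheme $\Delta$ is curvilinear and lies on no line, so the conics through $\Delta$ define a quadratic birational map. They cut out on $C$ a complete linear system of degree three, whose members have sum $-s$. Thus for every $\gamma\in\Aut(C)$ with
\begin{equation}\label{condition}
3\gamma^{-1}(o)=-s
\end{equation}
there is a unique quadratic map $q_{\Delta,\gamma}\in\Dec(C)$ that is given by these conics and restricts to $\gamma$. For each such $\Delta$, some translation $\gamma$ satisfies \eqref{condition}.

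\begin{lem}\label{quadratic}
Let $q=q_{\Delta,\gamma}$. For $j=1,2,3$, let $n_j$ be the number of indices $i\leq j$ with $p_i=p_j$, and set $e_j=e_{p_j,n_j}$ and $e=e_1+e_2+e_3$. Let $\Delta'$ be the divisor formed by the points $p'_j=\gamma(p_j-s)$. Then $q_*$ is determined by
\[
q_*(2\ell-e)=\ell,\qquad q_*(\ell-e+e_j)=e_{p'_j,n_j},\qquad
q_*e_{p,\Delta(p)+i}=e_{\gamma(p),\Delta'(\gamma(p))+i}\quad(p\in C,\ i\geq1).
\]
\end{lem}

\begin{proof}
The map $q$ lifts to an isomorphism $Y(\Delta)\to Y(\Delta'')$ for some $\Delta''$ of degree three, and the first formula holds by construction. The classes $f_j=\ell-e+e_j$ are the only classes in $\Pic(Y(\Delta))$ that are orthogonal to $2\ell-e$, have square $-1$, and have degree $1$ on $C$. So the $q_*f_j$ are the three exceptional classes of $Y(\Delta'')$.

The restriction of $f_j$ to $C$ is the class of the point $p_j-s$. Hence $q_*f_j$ lies over $p'_j$, and $\Delta''=\Delta'$. We have $p'_i=p'_j$ if and only if $p_i=p_j$. If this holds and $n_i<n_j$, then $f_i-f_j=e_i-e_j$ is effective, so $q_*f_i$ comes from an earlier blow-up than $q_*f_j$. This gives the second formula. The third follows by blowing up further points of $C$ on both sides. The classes on the left form a basis of $\Lambda_{\omega_C}$.
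\end{proof}

For a subgroup $G\subset\Aut(C)$ that contains the translations, let $\Dec_G(C)$ be its preimage in $\Dec(C)$. The next lemma is essentially due to Pan \cite{Pan}.

\begin{lem}\label{pan}
The group $\Dec_G(C)$ is generated by the maps $l_\gamma$ and $q_{\Delta,\gamma}$ with $\gamma\in G$.
\end{lem}

\begin{proof}
Let $f\in\Dec_G(C)$ have degree $d>1$, and write $f_*^{-1}\ell=d\ell-\sum m_{p,i}e_{p,i}$. The $m_{p,i}$ are the multiplicities of $f$ at its base-points, and $m_{p,i}\geq m_{p,i+1}$. So we can choose three base-points of largest multiplicities $m_1,m_2,m_3$ that form an effective divisor $\Delta$ on $C$. Noether's inequality states that $m_1+m_2+m_3>d$ (see \cite{Alb}). By B\'ezout's theorem, $\Delta$ lies on no line. For a translation $\gamma$ satisfying \eqref{condition}, the map $f q_{\Delta,\gamma}^{-1}$ has degree $2d-m_1-m_2-m_3<d$. We conclude by induction on $d$.
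\end{proof}

\begin{prop}\label{transport}
Let $\alpha\colon C\to C'$ be an isomorphism of abstract groups between two smooth plane cubics. Let $G\subset\Aut(C)$ be a subgroup containing the translations such that $G'=\alpha G\alpha^{-1}$ consists of automorphisms of the curve $C'$. Then there is a degree preserving isomorphism $\theta\colon\Dec_G(C)\to\Dec_{G'}(C')$ such that $\theta(f)|_{C'}=\alpha\circ f|_C\circ\alpha^{-1}$ for all $f$.
\end{prop}

\begin{proof}
Define an isometry $\hat\alpha\colon\Lambda_{\omega_C}\to\Lambda_{\omega_{C'}}$ by $\ell\mapsto\ell$ and $e_{p,i}\mapsto e_{\alpha(p),i}$. The conditions for the existence of $l_\gamma$ and $q_{\Delta,\gamma}$ involve only the abstract group $C$ and its permutation $\gamma$. The same holds for the formulas in \eqref{linear} and Lemma~\ref{quadratic}. So for $\gamma\in G$ and $\gamma'=\alpha\gamma\alpha^{-1}$, conjugation by $\hat\alpha$ takes the actions of $l_\gamma$ and $q_{\Delta,\gamma}$ to those of $l_{\gamma'}$ and $q_{\alpha(\Delta),\gamma'}$. By Lemmas~\ref{pan} and~\ref{faithful}, it defines an isomorphism $\theta$, which preserves degrees. The formula for the restriction holds on the generators, hence everywhere.
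\end{proof}

\section{Proofs of the main theorems}

\subsection{Toric models}

For a commutative group $G$ we denote by $\VV(G)=\Q_2\otimes_{\Z_2}\varprojlim_k G[2^k]$ its rational Tate module. This construction preserves injections. The module $\VV(T)\simeq\Q_2^n$ is the standard representation of $\SL_n(\Z)$, so it is absolutely irreducible.

\begin{proof}[Proof of Theorem~\ref{toric}]
A toric model clearly gives an isomorphism of groups. Conversely, let $\varphi\colon\cS_n\to\Bir(X,\omega)$ be an isomorphism, and set $B=\varphi(T)$ and $N=\varphi(\SL_n(\Z))$. By Corollary~\ref{centralizer}, Proposition~\ref{structure} applies to $B$. Let $B^\circ$, $K$ and $H$ be as there.

The commutative group $H(K)$ contains $B^\circ$ and preserves $\omega$. By Corollary~\ref{centralizer}, the centralizer of $B^\circ$ in $\Bir(X,\omega)$ is $B$. Hence
\[
B^\circ\subset H(K)\subset B.
\]
In particular, $H(K)$ is uncountable. By Chevalley's structure theorem there is an exact sequence of $K$-groups
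\[
0\to Q\times W\to H\to A\to0,
\]
where $Q$ is a torus, $W$ is a vector group and $A$ is an abelian variety. The normalizer of $B$ acts semilinearly on each of them.

\smallskip
\emph{Step 1: the torus $Q$ is non-trivial.} Assume the contrary. Then $H(K)\to A(K)$ is surjective with uniquely divisible kernel, so it induces an isomorphism on torsion. Let $A_0$ be the $K/\C$-trace of $A$. This is the largest complex abelian variety whose base change to $K$ embeds in $A$. By the Lang--N\'eron theorem, $A(K)/A_0(\C)$ is finitely generated (see \cite{Con}).

Suppose that $A_0\neq0$. By the universal property of the trace, $N$ acts on $A_0$ by automorphisms of complex abelian varieties. The representation $\VV(A_0(\C))$ of $N$ is non-zero and embeds in $\VV(A(K))=\VV(H(K))\subset\VV(B)$. So it equals $\VV(B)$ and is absolutely irreducible. Hence $H_1(A_0,\Q)$ is absolutely irreducible too. This is impossible, because $N$ preserves the Hodge decomposition of $H_1(A_0,\C)$.

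Suppose that $A_0=0$. Then $A(K)$ is finitely generated, so $H(K)$ has finite torsion. Since $H(K)$ is uncountable, $W\neq0$. An element $b\in B$ acts semilinearly on the $K$-vector space $W(K)$ by conjugation. This action is trivial, as $B$ is commutative. Hence $b$ acts trivially on $K$, and $b\in H(K)$ by Proposition~\ref{structure}(b). So $B=H(K)$ has finite torsion, which contradicts $B\simeq T$.

\smallskip
\emph{Step 2: $K=\C$.} Since $B$ is divisible, $H(K)/2H(K)$ is a quotient of the $2$-torsion of the countable group $B/H(K)$. By Step 1 and Lemma~\ref{divisible}, we get $K=\C$. So we may take $X=H$. The form $\omega$ is then translation invariant, and $B=H(\C)$ by Proposition~\ref{structure}(b).

\smallskip
\emph{Step 3: $H$ is a torus of dimension $n$.} The subspace $\VV(Q(\C))$ of $\VV(B)$ is non-zero and $N$-stable, so it is the whole space. As $\dim\VV(B)=\dim Q+2\dim A$, it follows that $\dim Q=n$ and $A=0$. Thus $H=Q\times W$.

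If $W\neq0$, consider the automorphism of $H$ that inverts one coordinate of $Q$ and changes the sign of one coordinate of $W$. It preserves $\omega$, normalizes $B$, and has determinant $-1$ on $\VV(B)$. But by Corollary~\ref{centralizer}, the normalizer of $T$ in $\cS_n$ acts on $\VV(T)$ with determinant $1$. Hence $W=0$, and an isomorphism $H\simeq T$ gives the required map $g$.
\end{proof}

\subsection{Automorphisms in dimension two}

We return to the notation of Section~\ref{triangle}. The following lemma recovers the function $1+x$ from the relation $P^5=\id$.

\begin{lem}\label{pentagon}
Let $r\in\C(x)$ satisfy $r(0)\in\C^*$ and $r(x)=x\,r(1/x)$. If the fifth power of the map $(y,r(y)/x)$ is the identity, then $r=1+x$.
\end{lem}

\begin{proof}
Define $x_k\in\C(x,y)$ by $x_0=x$, $x_1=y$ and $x_{k+1}x_{k-1}=r(x_k)$. By assumption $x_3=x_{-2}$, that is, $x\,r(r(y)/x)=y\,r(r(x)/y)$. By the symmetry of $r$, this reads
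\begin{equation}\label{functional}
r(y)\,r\Big(\frac{x}{r(y)}\Big)=r(x)\,r\Big(\frac{y}{r(x)}\Big).
\end{equation}
Setting $x=0$ gives $r(y)=r(y/r(0))$. As $r$ has a simple pole at infinity, $r(0)=1$.

Write $r=1+bx^k+O(x^{k+1})$ with $b\neq0$ and $k\geq1$. Comparing the coefficients of $x^k$ in \eqref{functional}, we find $r(y)^{1-k}=r(y)-y\,r'(y)$. So $w=r^k$ satisfies $yw'=k(w-1)$, and therefore $r^k=1+kby^k$. This polynomial has simple roots, hence $k=1$. The symmetry of $r=1+bx$ gives $b=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{aut}]
The action $\alpha\mapsto\theta_\alpha$ was constructed in Proposition~\ref{theta}. Write $\Ad(g)$ for conjugation by $g$. The group $\cS_2^\pm$ is generated by $\cS_2$ and the involution $(x,y^{-1})$. Conjugation by this involution preserves $T$ and $\SL_2(\Z)$ and inverts $\mu$. Checking on generators, we see that it commutes with every $\theta_\alpha$. We obtain a homomorphism
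\[
\cS_2^\pm\rtimes\Aut(\C^*)\to\Aut(\cS_2),\qquad(g,\alpha)\mapsto\Ad(g)\circ\theta_\alpha,
\]
and it remains to prove that it is bijective. We will use the monomial maps
\[
E=(x,xy),\qquad E'=(xy,y),\qquad\iota=(x^{-1},y^{-1}).
\]
The first two generate $\SL_2(\Z)$. Conjugation by $\iota$ sends $(x,r(x)y)$ to $(x,y/r(1/x))$. In particular,
\begin{equation}\label{relation}
\mu\cdot\iota\mu\iota=E.
\end{equation}

Assume that $\Ad(g)\theta_\alpha=\id$. Then $g$ normalizes $T$ and centralizes $\SL_2(\Z)$ and $\mu$. By Corollary~\ref{centralizer}, the first two conditions give $g\in\{\id,\iota\}$. The third excludes $\iota$. So $g=\id$, and then $\alpha=\id$. This proves injectivity.

Now let $\varphi\in\Aut(\cS_2)$. We compose $\varphi$ with elements of the image until it becomes the identity.

\smallskip
\emph{Step 1: the torus.} By Theorem~\ref{toric} and Lemma~\ref{sign}, we may assume that $\varphi(T)=T$. Then $\varphi$ preserves the normalizer $T\rtimes\SL_2(\Z)$. So $\varphi|_T$ normalizes the ring of endomorphisms of $T$ generated by $\SL_2(\Z)$, which is $M_2(\Z)$. Every automorphism of the ring $M_2(\Z)$ is inner. After conjugating by an element of $\GL_2(\Z)\subset\cS_2^\pm$, we may thus assume that $\varphi|_T$ commutes with $M_2(\Z)$. Then $\varphi|_T=\alpha\times\alpha$ for some $\alpha\in\Aut(\C^*)$. Composing with $\theta_\alpha^{-1}$, we get $\varphi|_T=\id$.

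\smallskip
\emph{Step 2: the monomial maps.} The centralizer of $\{1\}\times\C^*$ in $\cS_2$ is
\[
J=\{(\lambda x,r(x)y)\mid\lambda\in\C^*,\ r\in\C(x)^*\},
\]
and it is preserved by $\varphi$. Let $U\simeq\C(x)^*$ be the subgroup given by $\lambda=1$. The derived group of $J$ lies in $U$ and contains the element with $r=(1+2x)/(1+x)$. This function is not invariant under $x\mapsto\lambda x$ for any $\lambda\neq1$. Hence $U$ is the centralizer in $J$ of the derived group, and $\varphi(U)=U$.

The element $\varphi(E)E^{-1}$ lies in $U$ and centralizes $T$. So $\varphi(E)=(x,axy)$ for some $a\in\C^*$. Exchanging the roles of $x$ and $y$, we find $\varphi(E')=(bxy,y)$ for some $b\in\C^*$. After conjugating by $(a,b)\in T$, the automorphism $\varphi$ fixes $E$ and $E'$. So it is the identity on $T\rtimes\SL_2(\Z)$.

\smallskip
\emph{Step 3: the map $\mu$.} Write $\varphi(\mu)=(x,r(x)y)$. Applying $\varphi$ to \eqref{relation} gives $r(x)=x\,r(1/x)$. Let $m$ be the order of $r$ at $0$. Then its order at infinity is $m-1$, so its divisor on $\C^*$ has degree $1-2m$.

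The automorphism of $\C(x)^*$ induced by $\varphi$ fixes $\C^*x^{\Z}$ and commutes with the substitutions $x\mapsto\lambda x$. So it acts on the group $\C(x)^*/\C^*x^{\Z}$ of divisors on $\C^*$, and on the coinvariants of this group under the substitutions. The degree identifies the coinvariants with $\Z$, and $1+x$ is a generator. Hence $1-2m=\pm1$, that is, $m\in\{0,1\}$.

Let $\beta\in\Aut(\C^*)$ be the inversion. The automorphism $\psi=\Ad(\iota)\theta_\beta$ is the identity on $T\rtimes\SL_2(\Z)$, and $\psi(\mu)=\mu^{-1}E$ by \eqref{relation}. Replacing $\varphi$ by $\varphi\psi$ replaces $r$ by $x/r$, and $m$ by $1-m$. We may therefore assume that $m=0$.

Now $\varphi(P)=(y,r(y)/x)$ has order five, so $r=1+x$ by Lemma~\ref{pentagon}. Thus $\varphi$ fixes $\mu$, and $\varphi=\id$ by Theorem~\ref{blanc}.
\end{proof}

\subsection{Decomposition groups of cubics}

\begin{proof}[Proof of Theorem~\ref{cubic}]
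The groups $C$ and $C'$ are both isomorphic to $(\mathbb R/\Z)^2$, so there is an isomorphism $\alpha\colon C\to C'$ of abstract groups. Let $G\subset\Aut(C)$ be the group of the maps $p\mapsto\pm p+b$, $b\in C$. Then $\alpha G\alpha^{-1}$ is the corresponding group for $C'$, and Proposition~\ref{transport} gives a degree preserving isomorphism $\theta\colon\Dec_G(C)\to\Dec_{G'}(C')$.

The restriction of $\theta(f)$ to $C'$ is a translation, or the identity, exactly when the same holds for $f|_C$. By \eqref{translations}, this proves the first statement. If the $j$-invariants are different from $0$ and $1728$, then $G=\Aut(C)$ and $G'=\Aut(C')$, which proves the second.
\end{proof}

\subsection{Examples and counterexamples}

We end with three examples that show how $\cS_2$ differs from the Cremona group.

\begin{exa}
Let $\tau$ be a field automorphism of $\C$, acting on the coefficients of birational maps. Checking on generators, we see that its action on $\cS_2$ is $\theta_\alpha$ for $\alpha=\tau|_{\C^*}$. Now take $\alpha(z)=z|z|^s$ with $s>0$. This is an automorphism of $\C^*$ with $\alpha(2)\neq2$. By the uniqueness in Theorem~\ref{aut} and by Lemma~\ref{sign}, $\theta_\alpha$ is not the composition of a field automorphism with conjugation by a birational map.
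\end{exa}

In the next two examples, a \emph{word} $w(t)$ is a product of variables $t=(t_1,\dots,t_k)\in T^k$, their inverses, and fixed elements of the group generated by $\SL_2(\Z)$ and $\mu$. Each word is a family parametrized by $T^k=(\C^*)^{2k}$.

\begin{exa}\label{hopf}
We construct a surjective endomorphism of $\cS_2$ that is not injective. Write $\C^*=\boldsymbol\mu_\infty\times L$, where $\boldsymbol\mu_\infty$ is the group of roots of unity and $L$ is a $\Q$-vector space of infinite dimension, written multiplicatively. Let $\beta$ be a surjective, non-injective endomorphism of $L$, and set $\alpha=\id\times\beta$.

We claim that $w(t)=\id$ implies $w(\alpha(t))=\id$, for every word $w$. The set $Z_w=\{t\mid w(t)=\id\}$ is Zariski closed by Lemma~\ref{families}, and it is stable under $\Aut(\C^*)$ by Proposition~\ref{theta}. Let $t\in Z_w$. We can write $t=\zeta\cdot M(u_1,\dots,u_d)$, where $\zeta$ is a torsion point, $M\colon(\C^*)^d\to(\C^*)^{2k}$ is a monomial map, and $u_1,\dots,u_d\in L$ are linearly independent.

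For all non-zero integers $n_i$, some automorphism of $L$ sends each $u_i$ to $u_i^{n_i}$. The tuples $(u_1^{n_1},\dots,u_d^{n_d})$ are Zariski dense in $(\C^*)^d$. Hence $Z_w$ contains $\zeta\cdot M((\C^*)^d)$. In particular, it contains $\alpha(t)=\zeta\cdot M(\beta(u_1),\dots,\beta(u_d))$, as claimed.

By Theorem~\ref{blanc}, the rule $w(t)\mapsto w(\alpha(t))$ therefore defines an endomorphism of $\cS_2$. Its image contains all the generators, and its kernel contains $\ker\beta\times\ker\beta\subset T$.
\end{exa}

\begin{exa}\label{fields}
For an algebraically closed subfield $k\subset\C$, let $\cS_2(k)$ be the group of elements of $\cS_2$ that are defined over $k$. If $f\in\cS_2(k)$, then for some word $w$ the set $\{t\mid w(t)=f\}$ is non-empty. It is closed and stable under $\Aut(\C/k)$, so it has a $k$-point. Hence $\cS_2(k)$ is generated by $T(k)$, $\SL_2(\Z)$ and $\mu$.

If $k$ is countable, then $k^*$ is the product of $\boldsymbol\mu_\infty$ and a $\Q$-vector space of countably infinite dimension. It has a complement in $\C^*$ that is a $\Q$-vector space of dimension $2^{\aleph_0}$. So for two countable algebraically closed subfields $k$ and $k'$ there is an $\alpha\in\Aut(\C^*)$ with $\alpha(k^*)=k'^*$. The automorphism $\theta_\alpha$ maps $\cS_2(k)$ onto $\cS_2(k')$. For instance,
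\[
\cS_2\big(\overline\Q\big)\simeq\cS_2\big(\overline{\Q(\pi)}\big),
\]
although the two fields are not isomorphic.
\end{exa}

\end{document}
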